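\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\on{\operatorname}
\newcommand\LL{\mathbb L}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cG{\mathcal G}
\newcommand\fm{\mathfrak m}
\newcommand\Sym{\on{Sym}}
\newcommand\Var{\on{Var}}
\newcommand\Mot{\on{Mot}}
\newcommand\Nm{\on{Nm}}

\begin{document}

\title{Inverting the Motivic Class Number Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The symmetric powers of a curve determine the class of its Jacobian in the Grothendieck ring of varieties. We prove a converse, and apply it in weight one to Grothendieck's question of how far the map from varieties to motives is from a bijection. Invert $\LL$, all $\LL^n-1$ and the nonzero integers. Then every linear relation between motives of curves follows from cutting, pasting and Gassmann relations between finite \'etale covers, and $h^1$ of every abelian variety is the motive of a virtual variety. We also study continuous measures on Kontsevich's completed ring with values in a non-archimedean field of characteristic zero. Each has a prime $p$ such that it is invariant under prime-to-$p$ isogenies of abelian varieties and, apart from one explicit case at $p=2$, under prime-to-$p$ isogenies of Jacobians of curves.
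\end{abstract}

\section{Introduction}

In this paper a variety is a reduced quasi-projective scheme over $\CC$, and a curve is smooth, projective and connected. The Grothendieck ring $K_0(\Var)$ is generated by classes $[X]$ of varieties, with $[X]=[Z]+[X\setminus Z]$ for $Z\subset X$ closed and $[X][Y]=[X\times Y]$. Put $\LL=[\mathbb A^1]$, and let $\hat K$ be the completion of $K_0(\Var)[\LL^{-1}]$ for the dimension filtration. In the 1964 letter that introduced this ring, Grothendieck described the realization
$$\chi:K_0(\Var)\to K_0(\Mot)$$
and asked how far it is from being bijective \cite{GS}. For us $\Mot$ is the category of Chow motives with rational coefficients.

Whether $\hat K$ sees geometry or only motives is the issue behind Litt's study \cite{Litt} of the stabilization conjecture of Vakil and Wood \cite{VW}. Litt showed that the leading term in $\hat K$ of a smooth projective variety determines its stable birational type, assuming either of two conjectures on $K_0(\Var)$. Borisov later disproved both conjectures \cite{Borisov}. Many elements of the kernel of $\chi$ are now known (for example \cite{Poonen,Borisov,Ganz,BL}), but we know of no description of that kernel, even on the span of curves.

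Our aim is to treat weight one. The starting point is the class number formula of \cite[Section 2]{Litt}, which extracts the class of the Jacobian $J$ of a curve $C$ from the classes $[\Sym^nC]$. We run this formula backwards. After inverting $\LL$, the $\LL^n-1$ and the nonzero integers, we obtain the following.
\begin{itemize}
\item Modulo relations between finite \'etale covers, the zeta function of $C$ depends only on the isogeny class of $J$, also in families (Theorem \ref{isogenythm}). These relations account for the whole kernel of $\chi$ on the span of curves (Corollary \ref{injcor}).
\item The image of $\chi$ contains every K\"unneth component of every abelian variety (Theorem \ref{surjthm}).
\end{itemize}
We then return to $\hat K$, with no relations imposed. We show that each continuous measure into a non-archimedean field of characteristic zero is invariant under prime-to-$p$ isogenies for some prime $p$ (Theorem \ref{measurethm}). For curves this last theorem has an exceptional case, involving slope $\frac12$ at $p=2$, which we have not been able to remove. We do not prove that curves with isomorphic Jacobians have equal classes in $\hat K$ itself.

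\subsection{Earlier work}
Kani and Rosen \cite{KR} obtain isogenies of Jacobians from relations between permutation representations. Konstantinou \cite{Kon} asks whether all such isogenies arise from a generalization of their construction. Theorem \ref{isogenythm} answers an analogue of this question, in which covers of higher-dimensional varieties and denominators in $\LL$ are allowed. Theorem \ref{surjthm} may be compared with Qiu's question \cite{Qiu} on which abelian varieties are virtual sums of Jacobians.

Two ideas are borrowed. Fried \cite{Fried} showed that a reciprocal polynomial is determined by its cyclic resultants (see also \cite{Hillar}), and Kedlaya \cite{Kedlaya} recovered the zeta function of a curve over a finite field from class numbers. We need a version over non-reduced rings, which allows roots of unity as zeros. The use of isomorphic tori to produce relations in $K_0(\Var)$, and the matrix in the proof of Proposition \ref{charprop}, are due to Ganz \cite{Ganz}; we follow the account of Becerra and Lupercio \cite[Section 2]{BL}.

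\section{Statements and Motivation}

Let
$$\Lambda=\QQ[\LL,\LL^{-1},(\LL^n-1)^{-1}: n\geq1],\qquad \cS=K_0(\Var)\otimes_{\ZZ[\LL]}\Lambda .$$
Thus $\cS$ is the Grothendieck ring of stacks, tensored with $\QQ$ \cite{Ekedahl}. Write $K_0(\Mot)_\Lambda=K_0(\Mot)\otimes_{\ZZ[\LL]}\Lambda$.

Some elements of the kernel of $\chi$ come from finite group theory. The letter $p$ will denote a prime or $1$. We set $\ZZ_{(1)}=\QQ$, and regard every integer as prime to $1$.

\begin{defn}[Gassmann relations]
Two finite \'etale covers $f_i:X_i\to Y$ ($i=1,2$) form a \emph{$p$-pair} if $f_{1*}\ZZ_{(p)}\simeq f_{2*}\ZZ_{(p)}$ as local systems. For a variety $B$, let $\cP_p(B)$ be the quotient of $K_0(\Var_B)\otimes_{\ZZ[\LL]}\Lambda$ by the $\Lambda$-span of the differences $[X_1]-[X_2]$ of $p$-pairs over $B$-varieties $Y$. We write $\cP(B)=\cP_1(B)$ and $\cP=\cP(\on{Spec}\CC)$.
\end{defn}

Pairs are stable under base change, so $\cP_p(B)$ is a ring. Pullback and pushforward descend to these quotients. For example, if $\ell$ is prime and $G=(\ZZ/\ell)^2$ acts freely on $X$, then
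\begin{equation}\label{basic}
[X]+\ell[X/G]=\sum_{H\subset G,\ \#H=\ell}[X/H]
\end{equation}
is the relation of a $p$-pair over $X/G$ for every $p\neq\ell$. The map $\chi$ factors through $\cP$, as we recall in Section 3.

If $C\to B$ is a family of curves with a section, we put
$$P_C(t)=(1-t)(1-\LL t)\sum_{n\geq0}[\Sym^n_BC]\,t^n=1+([C]-1-\LL)t+\cdots .$$
This is a polynomial, and the class number formula says that $P_C(1)$ is the class of the Jacobian $J(C)$.

\begin{thm}[Isogeny theorem]\label{isogenythm}
Let $C_1,\dots,C_r,C'_1,\dots,C'_s$ be families of curves with sections over a connected variety $B$. If $\prod J(C_i)$ and $\prod J(C'_j)$ are isogenous over $B$, then
$$\prod_iP_{C_i}(t)=\prod_jP_{C'_j}(t)\quad\text{in }\cP(B)[t].$$
\end{thm}

\begin{cor}[Injectivity in weight one]\label{injcor}
The map $\chi:\cP\to K_0(\Mot)_\Lambda$ is injective on the $\Lambda$-span of the varieties of dimension at most one. In particular, two curves have the same class in $\cP$ if and only if their Jacobians are isogenous.
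\end{cor}

\begin{thm}[Surjectivity in weight one]\label{surjthm}
For every abelian variety $A$ and every $i$, the class $[h^i(A)]$ is in the image of $\chi:\cS\to K_0(\Mot)_\Lambda$.
\end{thm}

By Murre's decomposition \cite{Murre}, the image then also contains the K\"unneth components and the transcendental motive of every smooth projective surface.

\begin{rem}
Before localization, distinct curves of positive genus are linearly independent, even modulo $\LL$ \cite{LL}. For instance, a genus two curve $C$ can have Jacobian isomorphic to a product $E\times E'$ of elliptic curves. Heinloth \cite{Heinloth} observed that the theta divisors $C$ and $E\cup E'$ are then not congruent modulo $\LL$. Theorem \ref{isogenythm} gives $[E\cup E']=[C]+\LL$ in $\cP$.
\end{rem}

We now drop the Gassmann relations.

\begin{defn}
A \emph{bounded measure} is a ring homomorphism $\mu:K_0(\Var)\to F$ to a non-archimedean valued field of characteristic zero, such that $q=\mu(\LL)$ satisfies $|q|>1$ and $|\mu(X)|\leq|q|^{\dim X}$ for all $X$.
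\end{defn}

For $F$ complete these are exactly the continuous homomorphisms $\hat K\to F$. We may and do take $F$ algebraically closed. Write $\mu(P_C)=\prod(1-\alpha t)$, and call $\log|\alpha|/\log|q|$ the \emph{slope} of the reciprocal root $\alpha$.

\begin{thm}\label{measurethm}
For every bounded measure $\mu$ there is a prime $p$ with the following properties.
\begin{enumerate}
\item[(a)] $\mu(X_1)=\mu(X_2)$ for every $p$-pair.
\item[(b)] If two abelian varieties are related by an isogeny of degree prime to $p$, they have the same measure.
\item[(c)] If $J(C)$ and $J(C')$ are related by an isogeny of degree prime to $p$, then $\mu(\Sym^nC)=\mu(\Sym^nC')$ for all $n$, except possibly when $p=2$ and one of $\mu(P_C),\mu(P_{C'})$ has two reciprocal roots $\alpha,-\alpha$ of slope $\frac12$.
\end{enumerate}
\end{thm}

The exception cannot occur if all slopes are $0$ or $1$. This is the analogue for $\mu$ of the equality of Newton and Hodge polygons in \cite[Section 5]{Litt}. So curves with isomorphic Jacobians are not separated by any bounded measure for which both are ordinary.

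Section 3 sets up a way of proving identities in $\cP_p$ by counting points. Section 4 contains the geometry, a class number formula for twisted powers of $J$. Section 5 inverts that formula and proves the first three results. Section 6 treats bounded measures.

\section{Preliminaries and Discussion}

We use the equivariant form of $\chi$ constructed by del Ba\~no and Navarro Aznar \cite{dBN}. For a finite group $G$ acting on $X$, the class $\chi(X)$ lifts to the Grothendieck group of motives with $G$-action. The lift is additive, equals $[h(X)]$ for $X$ smooth and projective, and satisfies $\chi(X/H)=\chi(X)^H$ for $H\subset G$. If $X_i\to Y$ is obtained from a $G$-torsor $\tilde Y$ and a $G$-set $A_i$, then $\chi(X_i)=(\chi(\tilde Y)\otimes\QQ[A_i])^G$. Hence $\chi$ factors through $\cP$.

Let $R$ be a $\Lambda$-algebra. Call $P\in1+tR[t]$ \emph{symmetric of genus $g$} if $P(t)=\LL^gt^{2g}P(1/\LL t)$. Kapranov's argument \cite{Kapranov} shows that $P_C$ is symmetric of genus $g(C)$. Indeed, with $\Sym^nC=\emptyset$ for $n<0$, Riemann--Roch gives
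$$[\Sym^nC]-\LL^{n+1-g}[\Sym^{2g-2-n}C]=[J]\,\frac{\LL^{n+1-g}-1}{\LL-1}\qquad(n\in\ZZ).$$
So the coefficients of $P_C$ satisfy $e_n=\LL^{n-g}e_{2g-n}$ for all $n$.

The following class of fields will play the role of finite fields.

\begin{defn}
A finite or profinite group is \emph{$p$-cyclic} if it has a closed normal pro-$p$ subgroup with procyclic quotient. For $p=1$ this means procyclic. A field $E\supset\CC$ is \emph{$p$-cyclic} if its absolute Galois group is.
\end{defn}

Finite extensions of $p$-cyclic fields are $p$-cyclic.

\begin{lem}[Counting principle]\label{countlem}
Let $X_i\to Y$ be finitely many quasi-finite morphisms and let $c_i\in\overline\QQ$. Suppose that $\sum c_i\,\#X_{i,y}(E)=0$ for every $p$-cyclic field $E$ and every $y\in Y(E)$. Then $\sum c_i[X_i]=0$ in $\cP_p(Y)\otimes\overline\QQ$.
\end{lem}

\begin{proof}
Choosing a $\QQ$-basis of $\overline\QQ$ and clearing denominators, we may take $c_i\in\ZZ$. After stratifying and collecting terms, $Y$ is smooth and connected and the sum is $[X_1]-[X_2]$ with $X_i\to Y$ finite \'etale. Let $G$ be the group of a connected Galois cover splitting both, and let $A_1,A_2$ be the corresponding $G$-sets.

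Let $H\subset G$ be $p$-cyclic, with normal $p$-subgroup $O$ and $H/O$ cyclic. Let $\cG_0\subset\cG$ be the preimages of $O\subset H$ in the absolute Galois group of $\CC(Y)$. Take a Sylow pro-$p$ subgroup $S$ of $\cG_0$, trivial if $p=1$. By the Frattini argument some $\sigma\in\cG$ normalizes $S$ and maps to a generator of $H/O$. The closed subgroup generated by $S$ and $\sigma$ is $p$-cyclic and maps onto $H$. The hypothesis for its fixed field gives $\#A_1^H=\#A_2^H$.

If $p=1$, the two permutation characters agree and we are done. For $p$ prime we use Conlon's theorem \cite[\S81B]{CR}: two finite $G$-sets have isomorphic permutation modules over $\ZZ_p$ if and only if each $p$-cyclic subgroup has equally many fixed points on them. Approximating an isomorphism modulo $p$ gives one over $\ZZ_{(p)}$.
\end{proof}

\begin{lem}\label{fieldlem}
Let $E$ be $p$-cyclic.
\begin{enumerate}
\item[(a)] If $E'/E$ is cyclic of degree $d$ prime to $p$, and $E''/E$ has degree $e$, then $E'\otimes_EE''$ is a product of $\gcd(d,e)$ fields.
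\item[(b)] If $M$ is a finite Galois module of order prime to $p$ and $H^0(E,M)=0$, then $H^1(E,M)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cG$ be the Galois group, $S$ the given pro-$p$ subgroup, and $\sigma$ a generator of $\cG/S$.

(a) The surjection $\cG\to\ZZ/d$ kills $S$. If $U\subset\cG$ has index $e$, then the index $e'$ of $US$ differs from $e$ by a power of $p$. So the image of $U$ in $\ZZ/d$ has index $\gcd(d,e')=\gcd(d,e)$.

(b) The group $H^1(\cG,M)=H^1(\cG/S,M^S)$ embeds in $M^S/(\sigma-1)M^S$, which has the same order as $M^{\cG}$.
\end{proof}

\section{Class Numbers of Twisted Jacobians}

Over a finite field, the class numbers of the constant field extensions of $C$ are products of values of $P_C$ at roots of unity. Since $\CC$ has no finite extensions, we use a family of Kummer extensions instead.

Fix positive integers $a,b$ with $m=ab$ prime to $p$. Let $T=B\times\Gm$, and for $c\mid m$ let $T_c\to T$ be the cover given by the $c$-th power map. For a $B$-variety $W$, let $W_c\to T$ be the Weil restriction of $W\times_BT_c$ along $T_c\to T$. Its $E$-points over $\tau\in T(E)$ are the points of $W$ over $E_c=E[x]/(x^c-\tau)$.

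Call $\tau$ \emph{inert} if $E_m$ is a field. The idempotent
$$w=\prod_{\ell\mid m,\ \ell\text{ prime}}\Bigl(1-\frac{[T_\ell]}{\ell}\Bigr)\in\cP_p(T)$$
counts $1$ at inert points and $0$ at the others. Its pushforward to $B$ is the unit $(\LL-1)\varphi(m)/m$. In particular,
\begin{equation}\label{winj}
y\mapsto wy\ \text{ is injective from }\cP_p(B)\text{ to }\cP_p(T).
\end{equation}

For an abelian scheme $A$ over $B$, and for a polynomial $P$, define
$$A_{a,b}=\ker(\Nm:A_{ab}\to A_a),\qquad N_{a,b}(P)=\prod_{\xi^{ab}=1,\ \xi^a\neq1}P(\xi).$$
\'Etale locally on $T$, the scheme $A_{a,b}$ is $A^{a(b-1)}$. The expression $N_{a,b}(P)$ is an integer polynomial in the coefficients of $P$. Both constructions are compatible with products.

\begin{prop}[Twisted class number formula]\label{cnprop}
Let $C\to B$ be a family of curves with a section, with Jacobian $J$. Then $w[J_{a,b}]=wN_{a,b}(P_C)$ in $\cP_p(T)$.
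\end{prop}

It is not enough to divide the class number of $C_m$ by that of $C_a$, since class numbers may be zero divisors. We avoid division by keeping track of divisor classes.

\begin{proof}
Extend coefficients to $\overline\QQ$. For $c\mid m$, let $R_c$ be $w\cP_p(J_c)$ with the convolution product given by the group law of $J_c$ over $T$. It is a commutative algebra over $w\cP_p(T)$. The pushforwards $\Nm_!:R_{cd}\to R_c$ and $\int:R_c\to w\cP_p(T)$ are algebra homomorphisms. Let $\mathbf 1_c=w[J_c\xrightarrow{\rm id}J_c]$; this is not the unit of $R_c$. Translation in $J_c$ shows that
\begin{equation}\label{absorb}
\mathbf 1_c*y=\Bigl(\int y\Bigr)\mathbf 1_c\qquad(y\in R_c).
\end{equation}
Using the Abel--Jacobi maps defined by the section, set
$$z_c(t)=\sum_{n\geq0}w\,[(\Sym^nC)_c\to J_c]\,t^n\in R_c[[t]].$$

We first claim that, for $cd\mid m$,
\begin{equation}\label{euler}
\Nm_!\,z_{cd}(t^d)=\prod_{\eta^d=1}z_c(\eta t).
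\end{equation}
The coefficients of $t^n$ on the two sides are combinations of varieties finite over $(\Sym^nC)_c$, through the norm of divisors on the left and the sum of divisors on the right. These maps are compatible with the maps to $J_c$. By Lemma \ref{countlem} it suffices to compare weighted point counts in the fibres, over a $p$-cyclic field $E$ and an inert $\tau$.

A point of $(\Sym^nC)_c$ is then an effective divisor on the curve over the $p$-cyclic field $E_c$. Let $v$ be a closed point of this curve, of degree $e$, and put $\delta=\gcd(d,e)$. By Lemma \ref{fieldlem}(a), $v$ splits over $E_{cd}$ into $\delta$ points, each with norm $(d/\delta)v$. The generating series of the two counts are therefore Euler products, whose factors at $v$ are
$$(1-u_v^{d/\delta})^{-\delta}\qquad\text{and}\qquad\prod_{\eta^d=1}(1-\eta^eu_v)^{-1}.$$
These are equal, which proves (\ref{euler}).

Next, for large $n$ the map $\Sym^nC\to J$ is the projectivization of a vector bundle of rank $n-g+1$. A vector bundle on a finite cover of $J_c$ is trivial Zariski locally on $J_c$. Hence $(\Sym^nC)_c\to J_c$ is Zariski locally the pullback of $(\PP^{n-g})_c\to T$. The cells of $\PP^{n-g}$ give disjoint subvarieties $(\mathbb A^i)_c$ of $(\PP^{n-g})_c$, which are vector bundles of rank $ic$ over $T$. Their complement has no $E$-points over inert $\tau$, so $w$ kills it, by Lemma \ref{countlem}. Thus for large $n$ the coefficient of $t^n$ in $z_c$ is $(1+\LL^c+\dots+\LL^{c(n-g)})\mathbf 1_c$. It follows that
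$$\pi_c(t)=(1-t)(1-\LL^ct)z_c(t)$$
is a polynomial, with $\pi_c(1)=\mathbf 1_c$. Equation (\ref{euler}) becomes
\begin{equation}\label{eulerpoly}
\Nm_!\,\pi_{cd}(t^d)=\prod_{\eta^d=1}\pi_c(\eta t).
\end{equation}

Put $P_a=\int\pi_a$. Taking $(c,d)=(1,a)$ in (\ref{eulerpoly}) and integrating gives $P_a(t^a)=w\prod_{\zeta^a=1}P_C(\zeta t)$. Taking $(c,d)=(a,b)$ and $t=1$, and using (\ref{absorb}), gives
$$w\,[J_m\xrightarrow{\Nm}J_a]=\Bigl(\prod_{\eta^b=1,\ \eta\neq1}P_a(\eta)\Bigr)\mathbf 1_a=N_{a,b}(P_C)\,\mathbf 1_a .$$
Restrict this identity to the zero section of $J_a$.
\end{proof}

The advantage of the twists $A_{a,b}$ is that isogenies act bijectively on their points.

\begin{lem}\label{isoglem}
Let $f:A\to A'$ be an isogeny over $B$ of degree $n$ prime to $p$. If $b$ is prime to $n!$, then $w[A_{a,b}]=w[A'_{a,b}]$ in $\cP_p(T)$.
\end{lem}

\begin{proof}
Let $G=\ker f$. The induced map $A_{a,b}\to A'_{a,b}$ is an isogeny whose kernel $M$ has order prime to $p$. Over a $p$-cyclic field $E$ and an inert $\tau$,
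$$M(E)=\ker\bigl(\Nm:G(E_{ab})\to G(E_a)\bigr).$$
The group $\on{Gal}(E_{ab}/E_a)$ has order $b$, so it acts trivially on the set $G(E_{ab})$, which has at most $n$ elements. The norm is therefore multiplication by $b$, and $M(E)=0$. By Lemma \ref{fieldlem}(b), $H^1(E,M)=0$. So every fibre over an $E$-point has exactly one $E$-point, and Lemma \ref{countlem} applies.
\end{proof}

Combining Proposition \ref{cnprop}, Lemma \ref{isoglem} and (\ref{winj}), we obtain:

\begin{cor}\label{rescor}
Suppose that $\prod J(C_i)\to\prod J(C'_j)$ is an isogeny over $B$ of degree $n$ prime to $p$. Then
$$N_{a,b}\Bigl(\prod P_{C_i}\Bigr)=N_{a,b}\Bigl(\prod P_{C'_j}\Bigr)\quad\text{in }\cP_p(B)$$
for all $a$ prime to $p$ and all $b\equiv1\bmod p\cdot n!$.
\end{cor}

\section{Recovering a Polynomial From Its Resultants}

Let $F$ be an algebraically closed field of characteristic zero, and fix an integer $k\geq1$. We will meet finite subsets of $F^*$, and we attach the following data to each. Let $\Pi\subset F^*$ be a finitely generated group containing the subset and the $p$-th roots of unity. Let $M$ be a common multiple of $k$ and of the order of the torsion subgroup of $\Pi$. Choose a total group order on the free abelian group $\Pi^M$, and call $\gamma\in\Pi$ \emph{positive} if $\gamma^M>1$. If $\gamma$ is not torsion, exactly one of $\gamma^{\pm1}$ is positive.

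The functions $n\mapsto n^ju^n$, for $j\geq0$ and $u\in\Pi^M$, are linearly independent. Fix $a$, and consider a polynomial identity in $b$ and the $\gamma^{ab}$ which holds for all $b=1+Mn$. It remains true in the group ring $F[b][\Pi^M]$, with $b$ an indeterminate, after the substitution
\begin{equation}\label{subst}
\gamma^{ab}\longmapsto x_\gamma:=\gamma^a[\gamma^{aM}].
\end{equation}
We expand such identities in the Hahn series field $F(b)((\Pi^M))$.

A \emph{divisor} is a finitely supported function $D:F^*\to\ZZ$. Put $\|D\|=\sum|D(\alpha)|$. Let $V$ be the operator $(VD)(\alpha)=D(\alpha^p)$, so that $\|VD\|=p\|D\|$.

\begin{lem}\label{pointlem}
Let $P,Q\in1+tF[t]$, with $P/Q=\prod(1-\alpha t)^{D(\alpha)}$. Suppose that $N_{a,b}(P)=N_{a,b}(Q)$ for all $a$ prime to $p$ and all $b\equiv1\bmod k$. Choose $\Pi$ to contain the reciprocal roots of $P$ and $Q$. Let $D^+(\gamma)=D(\gamma)+D(\gamma^{-1})$ for positive $\gamma$, and $D^+=0$ elsewhere. If $p=1$, then $D^+=0$. If $p$ is prime, then $D^+=\Theta-V\Theta$ for some divisor $\Theta$.
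\end{lem}

\begin{proof}
We have $N_{a,b}(1-\alpha t)=(1-\alpha^{ab})/(1-\alpha^a)$, to be read as $b$ if $\alpha^a=1$. For $b\equiv1\bmod M$ this is nonzero, and it equals $1$ or $b$ when $\alpha$ is torsion. Apply (\ref{subst}) and use $1-x_{\gamma^{-1}}=-x_\gamma^{-1}(1-x_\gamma)$. We find that $\prod_\gamma(1-x_\gamma)^{D^+(\gamma)}$ is a single term $cb^r[u]$. Its lowest term is $1$, so
\begin{equation}\label{prodone}
\prod_\gamma(1-x_\gamma)^{D^+(\gamma)}=1\qquad\text{for all $a$ prime to $p$.}
\end{equation}

Suppose $D^+\neq0$, and let $u$ be the least value of $\gamma^M$ on its support. The coefficient of $[u^a]$ in (\ref{prodone}) gives
$$\sum_{\gamma^M=u}D^+(\gamma)\gamma^a=0\qquad\text{for all $a$ prime to $p$.}$$
The sum is over a coset of the cyclic torsion subgroup of $\Pi$. If $p=1$, Fourier inversion on this coset gives a contradiction.

If $p$ is prime, Fourier inversion shows that $D^+$ is invariant on this coset under the $p$-th roots of unity. Choose $\gamma$ in the coset with $e=D^+(\gamma)\neq0$, and let $\Theta_0$ be the divisor with the single value $e$ at $\gamma^p$. Since $\prod_{\zeta^p=1}(1-x_{\zeta\gamma})=1-x_{\gamma^p}$, the divisor $D^++\Theta_0-V\Theta_0$ still satisfies (\ref{prodone}). It is supported on positive elements and has norm at most $\|D^+\|-(p-1)|e|$. We conclude by induction on the norm.
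\end{proof}

We also need the infinitesimal form of the case $p=1$.

\begin{lem}\label{tangentlem}
Let $\rho\in F(t)$ be regular at $0$ and vanish at $\infty$, and let $\Sigma$ be the set of reciprocals of its poles. Choose $\Pi\supset\Sigma$. Suppose that
$$\sum_{\xi^{ab}=1,\ \xi^a\neq1}\rho(\xi)=0\qquad\text{for all $a\geq1$ and $b\equiv1\bmod M$.}$$
Then the set of non-torsion elements of $\Sigma$ is stable under inversion.
\end{lem}

\begin{proof}
No pole of $\rho$ occurs in these sums, since $b$ is prime to $M$. By partial fractions,
$$\rho=\sum_{\alpha\in\Sigma}c_\alpha(t\partial_t)\frac1{1-\alpha t}$$
for nonzero polynomials $c_\alpha$. Put $c_\alpha=0$ for $\alpha\notin\Sigma$. The contribution of $\alpha$ to the sum is the value at $t=1$ of
$$c_\alpha(t\partial_t)\Bigl(\frac{ab}{1-\alpha^{ab}t^{ab}}-\frac a{1-\alpha^at^a}\Bigr).$$
If $\alpha$ is torsion, then $\alpha^{ab}=\alpha^a$, and substituting $t=e^x$ shows that this value is a polynomial in $b$. Otherwise it is a constant plus $ab\cdot c_\alpha(ab\,s\partial_s)(1-s)^{-1}$, evaluated at $s=\alpha^{ab}$.

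Apply (\ref{subst}). Expand $(1-s)^{-1}$ as $\sum_{j\geq0}s^j$ if $\alpha$ is positive, and as $-\sum_{j\geq1}s^{-j}$ if $\alpha^{-1}$ is. Put $d_\gamma(x)=c_\gamma(x)-c_{\gamma^{-1}}(-x)$. The non-constant terms of the Hahn series give
$$\sum_{\gamma\text{ positive}}\ \sum_{j\geq1}d_\gamma(abj)\,x_\gamma^j=0 .$$
Suppose some $d_\gamma$ is nonzero, and let $u$ be the least $\gamma^M$ among these. The coefficient of $[u^a]$ gives $\sum_{\gamma^M=u}d_\gamma(x)\gamma^a=0$ in $F[x]$, for every $a\geq1$. This contradicts the nonvanishing of the Vandermonde determinant. So $c_\gamma(x)=c_{\gamma^{-1}}(-x)$ for all positive $\gamma$.
\end{proof}

The next proof shows why we inverted $\LL$ and the $\LL^n-1$.

\begin{prop}\label{monoprop}
Let $R$ be a $\Lambda$-algebra and let $P,Q\in R[t]$ be symmetric of genus $g$. If $N_{a,b}(P)=N_{a,b}(Q)$ for all $a\geq1$ and $b\equiv1\bmod k$, then $P=Q$.
\end{prop}

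\begin{proof}
We may assume that $R$ is finitely generated over $\Lambda$, and then that it is Noetherian and local, with maximal ideal $\fm$. Let $F$ be an algebraic closure of $R/\fm$. The image $q\in F$ of $\LL$ is neither zero nor a root of unity.

Let $\Sigma\subset F^*$ be a finite set which is stable under $\alpha\mapsto q/\alpha$, and whose non-torsion elements are stable under inversion. We claim that $\Sigma$ is empty. Indeed, a non-torsion $\gamma$ lies in $\Sigma$ if and only if $q\gamma$ does. Each coset of $q^\ZZ$ contains at most one torsion element. So if $\gamma\in\Sigma$, then $\Sigma$ contains either all $q^j\gamma$ with $j\geq0$ or all $q^j\gamma$ with $j\leq0$, which is impossible.

Over $F$, symmetry gives $D(\alpha)=D(q/\alpha)$ for the divisor $D$ of $P/Q$. By Lemma \ref{pointlem} with $p=1$, the claim applies to the support of $D$. Hence $P\equiv Q\bmod\fm$.

Now suppose $P\equiv Q\bmod\fm^n$ with $n\geq1$. Apply a linear functional $\fm^n/\fm^{n+1}\to R/\fm$ to $Q-P$, obtaining $\dot P\in F[t]$, and put $\rho=\dot P/P\in F(t)$. Then $\rho(0)=0$ and $\rho(1/qt)=\rho(t)$. Choose $\Pi$ to contain the reciprocal roots of $P$ in $F$. For $b\equiv1\bmod M$, the element $N_{a,b}(P)$ is nonzero in $F$, and the first-order variation of $N_{a,b}$ is $N_{a,b}(P)\sum_\xi\rho(\xi)$. So Lemma \ref{tangentlem} applies, and by the claim $\rho$ has no poles. Thus $\rho=0$ and $P\equiv Q\bmod\fm^{n+1}$. Krull's intersection theorem finishes the proof.
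\end{proof}

\begin{proof}[Proof of Theorem \ref{isogenythm}]
Apply Corollary \ref{rescor} with $p=1$, and then Proposition \ref{monoprop} with $R=\cP(B)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{injcor}]
An element of the span has the form $\lambda_0+\sum\lambda_i([C_i]-1-\LL)$, with $\lambda_i\in\Lambda$. Suppose that $\chi$ kills it, and pass to polarizable Hodge structures. Their Grothendieck group is free over $\ZZ[\LL^{\pm1}]$ on the simple objects up to Tate twist. So $\lambda_0=0$, and $\sum_i\lambda_im_{ij}=0$ for all $j$, where the $m_{ij}$ are the multiplicities of the simple isogeny factors of $J(C_i)$.

Every solution of this system over $\Lambda$ is a $\Lambda$-linear combination of integer solutions. An integer solution $(n_i)$ is an isogeny between two products of Jacobians. The coefficient of $t$ in Theorem \ref{isogenythm} then gives $\sum n_i([C_i]-1-\LL)=0$ in $\cP$.
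\end{proof}

For Theorem \ref{surjthm} we upgrade Proposition \ref{monoprop} to a formula.

\begin{prop}\label{formulaprop}
For each $g$ and $i$ there is a polynomial $\Phi_{g,i}$ over $\Lambda$, in finitely many variables indexed by pairs $(a,b)$, with the following property. The coefficient of $t^i$ in any symmetric polynomial $P$ of genus $g$, over any $\Lambda$-algebra, equals $\Phi_{g,i}\bigl((N_{a,b}(P))_{a,b}\bigr)$.
\end{prop}

\begin{proof}
We may assume $g\geq1$. Let $P$ be the universal symmetric polynomial over $U=\Lambda[e_1,\dots,e_g]$, and let $U'\subset U$ be the $\Lambda$-subalgebra generated by the $N_{a,b}(P)$. We must show that $U'=U$.

Give each $e_i$ degree one. The top homogeneous part of $N_{1,b}(P)$ is $N_{1,b}(P^\circ)$, where $P^\circ=P-1-\LL^gt^{2g}$. At any geometric point of $\PP^{g-1}_\Lambda$, the polynomial $P^\circ$ is nonzero of degree less than $2g$. It cannot vanish at a primitive $b$-th root of unity for each of $2g$ distinct primes $b$. So the corresponding $2g$ forms have no common zero in $\PP^{g-1}_\Lambda$, and their ideal contains all monomials of large degree. By induction on degree, $U$ is a finite $U'$-module.

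By Proposition \ref{monoprop}, the two maps $U\to U\otimes_{U'}U$ agree. Thus $U'\to U$ is a finite epimorphism of rings, and so it is surjective.
\end{proof}

For an abelian variety $A$, take $B$ to be a point and let $\langle A\rangle_{a,b}\in\cS$ be the class of $w[A_{a,b}]$ divided by $(\LL-1)\varphi(m)/m$. It depends only on the unpolarized variety $A$. Propositions \ref{cnprop} and \ref{formulaprop} give the inverse class number formula
$$[C]=1+\LL+\Phi_{g,1}\bigl((\langle J(C)\rangle_{a,b})_{a,b}\bigr)\quad\text{in }\cP .$$
The right side makes sense for abelian varieties that are not Jacobians, and this is the source of Theorem \ref{surjthm}.

\begin{proof}[Proof of Theorem \ref{surjthm}]
Let $g=\dim A$. By \cite{DM,Kun}, we have $h(A)=\bigoplus_{i=0}^{2g}h^i(A)$ functorially in $A$, with $h^1$ additive, $h^i(A)=\Sym^ih^1(A)$, and $h^{2g-i}(A)\simeq h^i(A)\otimes\LL^{g-i}$. So $P_A=\sum[h^i(A)]t^i$ is symmetric of genus $g$. By Proposition \ref{formulaprop}, it suffices to show that $\chi\langle A\rangle_{a,b}=N_{a,b}(P_A)$. We may check this for motives with coefficients in $\QQ(\zeta_m)$, since extension followed by restriction of coefficients is multiplication by an integer.

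Let $\Gamma\simeq\ZZ/m$ be the group of $T_m\to T$, and put $\Omega=\ker(\ZZ[\Gamma]\to\ZZ[\Gamma/a\Gamma])$ and $W=A\otimes\Omega$. For $d\mid m$,
$$A_{a,b}\times_TT_d=(W\times T_m)/d\Gamma .$$
The group $\Gamma$ acts trivially on the motive of the compactification $\PP^1$ of $T_m$, and fixes the two boundary points. So this variety has realization $(\LL-1)[h(W)^{d\Gamma}]$.

For $\gamma\in\Gamma$ put $\on{tr}(\gamma)=\sum_\psi\psi(\gamma)[h(W)^\psi]$, summed over the characters of $\Gamma$. Then $[h(W)^{d\Gamma}]$ is the average of $\on{tr}$ over $d\Gamma$. By inclusion-exclusion, $\chi\langle A\rangle_{a,b}$ is the average of $\on{tr}$ over the generators of $\Gamma$.

A generator $\gamma$ acts on $\Omega$, and on its dual, with eigenvalues the $\xi$ such that $\xi^{ab}=1$ and $\xi^a\neq1$, each occurring once. Since $h(W)=\Sym^\bullet(h^1(A)\otimes\Omega^\vee)$, we get $\on{tr}(\gamma)=\prod_\xi P_A(\xi)=N_{a,b}(P_A)$.
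\end{proof}

\section{Bounded Measures and Newton Polygons}

Fix a bounded measure $\mu$. We first show that it satisfies most Gassmann relations automatically.

\begin{lem}\label{toruslem}
Let $f_i:X_i\to Y$ be finite \'etale, with $Y$ connected and $f_{1*}\ZZ\simeq f_{2*}\ZZ$. Then $\mu(X_1)=\mu(X_2)$.
\end{lem}

\begin{proof}
Call such a pair \emph{integral}. For $X\to Y$ finite \'etale of degree $d$, define $\lambda_j(X)\in K_0(\Var_Y)$ by
$$\sum_j\lambda_j(X)t^j=\Bigl(\sum_j[\Sym^j_YX]t^j\Bigr)^{-1}.$$
R\"okaeus \cite{Rok} proved that the Weil restriction of $\Gm$ along $X\to Y$ has class $\sum_{j=0}^d\lambda_j(X)\LL^{d-j}$. His formula is stated over a field and spreads out over $Y$; see also \cite[Lemma 2.2]{BL}. For an integral pair the two tori are isomorphic. Since $\lambda_0=1$ and $\lambda_1(X)=-[X]$, we get
\begin{equation}\label{contract}
\mu(X_1)-\mu(X_2)=\sum_{j=2}^dq^{1-j}\,\mu\bigl(\lambda_j(X_1)-\lambda_j(X_2)\bigr).
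\end{equation}

Relative symmetric powers and fibre products of covers correspond to symmetric powers and tensor products of lattices. So they preserve integral pairs, and $\lambda_j(X_1)-\lambda_j(X_2)$ is an integer combination of differences of integral pairs over $Y$. Let $\epsilon\leq|q|^{\dim Y}$ be the supremum of $|\mu(X_1)-\mu(X_2)|$ over all integral pairs over $Y$. By (\ref{contract}), $\epsilon\leq\epsilon/|q|$. Hence $\epsilon=0$.
\end{proof}

\begin{prop}\label{charprop}
There is a prime $p$ such that $\mu(X_1)=\mu(X_2)$ for every $p$-pair.
\end{prop}

\begin{proof}
Define the product of pairs $(X_1,X_2)$ over $Y$ and $(X'_1,X'_2)$ over $Y'$ to be the pair
$$(X_1\times X'_1\sqcup X_2\times X'_2,\ \ X_2\times X'_1\sqcup X_1\times X'_2)$$
over $Y\times Y'$. Its difference is the product of the two differences. It is a $p$-pair if either factor is.

Suppose that the permutation lattices of the two pairs admit equivariant maps $f:M_1\to M_2$ and $g:M'_1\to M'_2$ with coprime nonzero determinants $r$ and $s$. Put $\bar f=rf^{-1}$ and $\bar g=sg^{-1}$, and choose integers with $ur+vs=1$. Then
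$$\begin{pmatrix}f&-v\bar g\\ g&u\bar f\end{pmatrix}:(M_1\otimes M'_1)\oplus(M_2\otimes M'_2)\to(M_2\otimes M'_1)\oplus(M_1\otimes M'_2)$$
has inverse $\left(\begin{smallmatrix}u\bar f&v\bar g\\-g&f\end{smallmatrix}\right)$. So the product pair is integral.

Now suppose that for each prime $p$ there is a $p$-pair $x_p$, over a connected base, whose difference has nonzero measure. The lattices of $x_2$ admit a map with nonzero determinant $r$, and $r\neq\pm1$ by Lemma \ref{toruslem}. The product $y$ of the $x_p$ with $p\mid r$ is a $p$-pair for every $p\mid r$. By the Chinese remainder theorem in the group of equivariant maps, the lattices of $y$ admit a map with determinant prime to $r$. So the product of $x_2$ and $y$ is integral. Its difference has nonzero measure because $F$ is a field, contradicting Lemma \ref{toruslem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measurethm}]
Take $p$ from Proposition \ref{charprop}. Then (a) holds, and $\mu$ extends to $\cP_p(\on{Spec}\CC)$.

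For (b), first let $A\to A'$ have prime degree $\ell\neq p$. Apply (\ref{basic}) to $A\times A\to A'\times A'$. The group $\on{SL}_2(\ZZ)$ permutes the $\ell+1$ intermediate quotients transitively, so each is isomorphic to $A\times A'$. Hence
$$\bigl(\mu(A)-\mu(A')\bigr)\bigl(\mu(A)-\ell\mu(A')\bigr)=0 .$$
Factoring a general isogeny of degree prime to $p$, we get $\mu(A)=n\mu(A')$ for a positive integer $n$. There is also such an isogeny in the other direction, so $\mu(A')=n'\mu(A)$ for a positive integer $n'$. In characteristic zero these equations force $\mu(A)=\mu(A')$.

For (c), let $D$ be the divisor of $\mu(P_C)/\mu(P_{C'})$. For any divisor, a subscript $s$ will denote its part of slope $s$. The coefficient of $t^i$ in either polynomial has absolute value at most $|q|^i$, so all slopes are at most $1$. By symmetry they lie in $[0,1]$, and $\|D_s\|=\|D_{1-s}\|$.

By Corollary \ref{rescor} we may apply Lemma \ref{pointlem}. Choose the order on $\Pi^M$ so that $|u|>1$ implies $u>1$. Then $D^+$ agrees with $D$ in positive slopes, and
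$$D_s=\Theta_s-V\Theta_{ps}\qquad(s>0).$$
Looking at the largest slope of $\Theta$, we see that $\Theta_s=0$ for $s>1$. So $D_s=\Theta_s$ for $s>1/p$. If $0<s<1/p$, then $1-s>1/p$, and
$$p\|\Theta_{ps}\|\leq\|\Theta_s\|+\|D_s\|=\|\Theta_s\|+\|\Theta_{1-s}\| .$$
Sum over these $s$. The intervals $(0,1/p)$ and $(1-1/p,1)$ are disjoint, so
$$p\sum_{0<s<1}\|\Theta_s\|\leq\sum_{0<s<1}\|\Theta_s\| .$$
Thus $\Theta_s=0$ for $0<s<1$. It follows that $D$ has slopes only in $\{0,1/p,1\}$, and that $D_{1/p}=-VD_1$.

If $D_{1/p}=0$, then $D_1=0$, and $D_0=0$ by symmetry. In this case $\mu(P_C)=\mu(P_{C'})$, as required. If $D_{1/p}\neq0$, symmetry forces $1/p=1-1/p$, so $p=2$. Then $D_{1/2}=-VD_1$ is nonzero and invariant under $\alpha\mapsto-\alpha$, which is the stated exception.
\end{proof}

Theorem \ref{measurethm} has a consequence that does not mention measures. Let $\Delta_C\in K_0(\Var)$ be the resultant of $P_C(t)$ and $P_C(-t)$. It is nonzero, since the Euler characteristic sends $P_C$ to $(1-t)^{2g}$. For $y\in K_0(\Var)[\LL^{-1}]\otimes\QQ$, let $\dim y$ denote its level in the dimension filtration.

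\begin{cor}
Suppose that $J(C)\simeq J(C')$ as unpolarized abelian varieties, and put $y=\Delta_C\Delta_{C'}([C]-[C'])$. Then $\frac1n\dim(y^n)\to-\infty$.
\end{cor}

\begin{proof}
Complete $K_0(\Var)[\LL^{-1}]\otimes\QQ$ for the seminorm $2^{\dim}$. Every point of the Berkovich spectrum of the resulting Banach ring gives a bounded measure. That measure kills $y$ by Theorem \ref{measurethm}(c), since in the exceptional case it kills $\Delta_C\Delta_{C'}$. The spectral radius of $y$ is the maximum of its absolute values on the spectrum \cite[Theorem 1.3.1]{Berkovich}, so it is zero.
\end{proof}

\begin{rem}
Every prime is needed in Theorem \ref{measurethm}(a). By Bittner's presentation \cite{Bittner}, the Poincar\'e polynomial of smooth projective varieties with $\mathbb F_p$-coefficients extends to a bounded measure, valued in $\QQ(u)$ with the degree valuation. Let $(\ZZ/p)^2$ act freely on a simply connected smooth projective variety \cite{Serre}. The coefficients of $u$ on the two sides of (\ref{basic}), with $\ell=p$, are $2p$ and $p+1$. So $p$ is the only prime that works for this measure.
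\end{rem}

\begin{rem}
The exception at $p=2$ cannot be removed by using only class numbers in odd degree. The symmetric polynomials
$$(1+t)(1+qt)(1+q^2t^4)\qquad\text{and}\qquad(1+t^2)(1+q^2t^2)(1+qt^2)$$
have the same product over the $m$-th roots of unity for every odd $m$, namely $2(1+q^m)(1+q^{2m})$. We know of no measure that realizes this ambiguity for curves with isomorphic Jacobians.
\end{rem}

\begin{question}
Do curves with isomorphic Jacobians have the same class in $\hat K$? Is $\chi:\cP\to K_0(\Mot)_\Lambda$ bijective?
\end{question}

\end{document}
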